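\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\tw}{\mathsf{T}}
\newcommand{\ki}{\mathsf{K}}
\newcommand{\li}{\mathsf{L}}
\newcommand{\sh}{\mathsf{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Symp}{\mathrm{Symp}^\omega_\rho(\A)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

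\title{Analytic symplectomorphisms of the cylinder close to the identity with positive metric entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the real-analytic form of Herman's positive entropy conjecture on the closed cylinder. The identity, and more generally every rotation, is a limit of analytic symplectomorphisms with positive metric entropy, uniformly on any prescribed complex neighbourhood. As in the analytic Anosov--Katok constructions of Berger and Delaporte, the property is first obtained by a scheme in finite regularity, which is then made analytic by deforming the complex structure.
\end{abstract}

\tableofcontents

\section{Introduction}

Area preserving maps which are close to integrable ones are expected to be chaotic on sets of positive area. This is the positive entropy problem, which goes back to Kolmogorov and Sinai (see \cite{Kat5}). Herman conjectured in \cite{Her98} that the identity of the disk is a $C^\infty$-limit of symplectomorphisms with positive metric entropy. Berger and Turaev proved this in \cite{BT19}.

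Their examples contain a non-uniformly hyperbolic island bounded by heteroclinic links. A perturbation usually breaks the links, and they restore them by corrections with small support. No such corrections exist in the analytic category. The analytic constructions of positive metric entropy by Gerber \cite{Ger85}, Lewowicz and Lima de S\'a \cite{LL91}, Przytycki \cite{Prz82} and Berger \cite{Ber23} do not give maps close to the identity. Gelfreich and Turaev \cite{GT10} showed that small analytic perturbations can \emph{approximate} any symplectic dynamics after renormalization, but positive metric entropy is not known to survive an approximation. To our knowledge, the analytic form of Herman's conjecture has remained open on every surface.

The Approximation by Conjugacy (AbC) method \cite{AK70} met a similar obstacle, which was recently removed by Berger \cite{Ber22,Ber24}. His AbC Principle turns a scheme carried out in finite regularity into an analytic map, by letting the complex structure vary during the construction. Delaporte \cite{Del25} showed that ergodicity and maximal local emergence follow from schemes involving only the $C^0$ and $C^1$ topologies, and thus obtained analytic pseudo-rotations with these properties. That Principle is designed for limits of conjugates of rotations and does not provide entropy. We keep its two steps, a flexible scheme followed by a deformation of the complex structure, and we replace rotations by integrable flows. This gives our main result, in which $\A=\R/2\pi\Z\times[-1,1]$ is the closed cylinder.

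\begin{mainthm}\label{thm:A}
For all $\rho,\epsilon>0$ there is an analytic symplectomorphism $f$ of $\A$ with positive metric entropy, which extends holomorphically to $\{|\Im\theta|<\rho,\ |y|<1+\rho\}$ and is $\epsilon$-close to the identity on this domain. The Lyapunov exponents of $f$ are non-zero almost everywhere on a non-empty open set.
\end{mainthm}

The complex domain is prescribed before $\epsilon$, so the approximation holds in the analytic topology, and not only in the $C^\infty$ topology. The statement passes to all rotations $R_\alpha(\theta,y)=(\theta+\alpha,y)$.

\begin{mainthm}\label{thm:B}
Theorem~\ref{thm:A} holds with the identity replaced by any rotation $R_\alpha$.
\end{mainthm}

Our gluing is done along arcs which cross the surface and are everywhere transverse to a flow. Such arcs do not exist on the disk or the sphere, and we do not settle the conjecture there. We also make no claim about typical maps.

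In Section~\ref{sec:principle} we define twist schemes, which are finite compositions of horizontal and vertical shears of an infinite cylinder. We state that one of them produces non-zero Lyapunov exponents, and that all of them can be realized by return maps of analytic maps close to the identity. The main theorems follow.

In Section~\ref{sec:hyp} we build the scheme, using the $C^2$ topology only. It comes from Katok's slowing down of a toral automorphism \cite{Kat79}. Its hyperbolicity survives perturbations which preserve two boundary circles and two $1$-jets, in the spirit of the conditional stability results of \cite{Ger85,BT19}. The important point is that the dynamics near the two circles can be made arbitrarily slow \emph{without increasing the number of shears}.

In Section~\ref{sec:real} we prove the realization principle. Horizontal shears arise when an integrable flow crosses a nearly degenerate curve of fixed points. Vertical shears are inserted by cutting the complexified cylinder and gluing it back. Because the boundary circles are slow, their complexifications remain under control, and one last gluing map makes them exactly invariant. Gluing by maps which commute with the dynamics is classical for the realization of analytic invariants \cite{Vor81}. A smooth realization of arbitrary dynamics by return maps of maps close to the identity is given in \cite{BGH}.

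\addcontentsline{toc}{section}{Notation}
\section*{Notation}

\paragraph{Surfaces and spaces.}
Let $\T=\R/2\pi\Z$. The cylinder $\A$ has coordinates $(\theta,y)$ and area form $d\theta\wedge dy$. A Hamiltonian $H$ generates the vector field $X_H=(\partial_yH,-\partial_\theta H)$. We put
\[\A_\rho=\{(\theta,y)\in\C/2\pi\Z\times\C:\ |\Im\theta|<\rho,\ |y|<1+\rho\}\]
and write $|\cdot|_\rho$ for the supremum norm on $\A_\rho$. The set $\Symp$ consists of the analytic symplectomorphisms of $\A$ which extend holomorphically to $\A_\rho$. A holomorphic map is \emph{real} if it commutes with complex conjugation.

We also use the infinite cylinder $\M=\T\times\R$, with coordinates $(t,Y)$, and the weighted distance
\[d(G,G')=\max_{|\alpha|\le2}\ \sup_{\M}\ e^{|Y|}\,|D^\alpha(G-G')|\]
between maps of $\M$. Differences of angles are taken in $\T$.

\paragraph{Twists and kicks.}
The \emph{twist} $\tw_W$, the \emph{kick} $\ki_V$ and the map $\li_\kappa$ are the symplectomorphisms
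\[\tw_W(t,Y)=(t+W(Y),Y),\quad \ki_V(t,Y)=(t,Y+V(t)),\quad
\li_\kappa(t,Y)=\Big(t+\kappa\sin t,\frac{Y}{1+\kappa\cos t}\Big).\]
Here $\kappa>0$ is small. We always write $\Lambda=1/\kappa$ and $Z_\kappa=\T\times[-\Lambda,\Lambda]$. We put $\ki=\ki_{-\cos}$ and $\sh=\tw_\sigma$, where $\sigma$ is a fixed smooth function equal to $0$ for $Y\le-1$ and to $\pi$ for $Y\ge1$.

\paragraph{Entropy.}
Metric entropy refers to the normalized area. By Pesin's formula \cite{Pes77}, the metric entropy of a $C^2$ area preserving diffeomorphism of a compact surface is the integral of its largest Lyapunov exponent.

\section{Realization Principle}\label{sec:principle}

\begin{defin}[Twist scheme]\label{def:scheme}
A \emph{twist scheme} is a family $(G_p)_{p\in\B}$, indexed by a closed Euclidean ball, of compositions of finitely many kicks and twists taken in a fixed order, such that:
\begin{enumerate}[label=\alph*)]
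\item the kick functions $V$ are independent of $p$, are trigonometric polynomials with zero mean, and their sum is $-\cos t$;
\item each twist function $W$ is smooth and affine in $p$, and near each end of $\R$ it has the form $2\pi k+ce^{-|Y|}$, with $k\in\Z$ independent of $p$.
\end{enumerate}
We put $G_{p,\kappa}=\sh^{-1}\li_\kappa\,\sh\, G_p$. A \emph{realization at scale $\kappa$} is a $C^2$-continuous family $(F_p)_{p\in\B}$ of smooth symplectomorphisms of $Z_\kappa$, preserving each boundary circle, such that
\[\|F_p-G_{p,\kappa}\|_{C^2(Z_\kappa)}\le\kappa^{10}.\]
\end{defin}

Near the ends of $\M$, the map $G_p$ is exponentially close to $\ki$. The role of $\sh^{-1}\li_\kappa\sh$ is to close up the ends. Indeed, near the lower end, $\sh^{-1}\li_\kappa\sh\ki$ is equal to
\begin{equation}\label{eq:A}
A_\kappa:\ (t,Y)\mapsto\Big(t+\kappa\sin t,\ \frac{Y+\Lambda}{1+\kappa\cos t}-\Lambda\Big),
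\end{equation}
which preserves $\{Y=-\Lambda\}$. Near the upper end it equals $\iota A_\kappa\iota$, where $\iota(t,Y)=(\pi-t,-Y)$, and so it preserves $\{Y=\Lambda\}$.

\begin{defin}
A symplectomorphism $F$ of $Z_\kappa$ is \emph{induced} by a map $f$ of $\A$ if there are an integer $n_0$ and an embedding $\jmath:[0,2\pi]\times[-\Lambda,\Lambda]\to\A$ with the following property. For almost every $z$ there is $1\le n\le n_0$ such that $f^n\circ\jmath=\jmath\circ F$ near $z$.
\end{defin}

The next two statements are proved in Sections~\ref{sec:hyp} and~\ref{sec:real}.

\begin{prop}\label{prop:hyp}
There is a twist scheme such that, for every small enough $\kappa$, every realization at scale $\kappa$ contains a map $F_p$ whose Lyapunov exponents are non-zero almost everywhere.
\end{prop}

\begin{theorem}[Realization Principle]\label{thm:principle}
Let $(G_p)$ be a twist scheme and let $\rho,\epsilon>0$. For every small enough $\kappa$ there is a realization $(F_p)$ at scale $\kappa$ such that each $F_p$ is induced by some $f_p\in\Symp$ with $|f_p-\id|_\rho<\epsilon$.
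\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply the Principle to the scheme of Proposition~\ref{prop:hyp}. We obtain a map $F$ with non-zero exponents almost everywhere, induced by some $f\in\Symp$ with $|f-\id|_\rho<\epsilon$. For almost every $z$, the differential $D\jmath$ identifies $DF^k(z)$ with $Df^{n_k}(\jmath(z))$, where $k\le n_k\le n_0k$. So $f$ has non-zero exponents almost everywhere on the image of $\jmath$, and Pesin's formula concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose integers $m$ and $n\ge1$ with $|\alpha-2\pi m/n|<\epsilon/2$, and let $f$ be given by Theorem~\ref{thm:A} for $n\rho$ and $\epsilon/2$. Lift $f$ by the covering $(\theta,y)\mapsto(n\theta,y)$ to a map $\tilde f\in\Symp$ with $|\tilde f-\id|_\rho<\epsilon/2$. Then $R_{2\pi m/n}\circ\tilde f$ is $\epsilon$-close to $R_\alpha$. It is also a lift of $f$, so it has the same exponents.
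\end{proof}

\section{Non-zero Lyapunov exponents}\label{sec:hyp}

We prove Proposition~\ref{prop:hyp}. By Lemma~\ref{lem:forms}, it is enough to find a field of quadratic forms $Q$ such that $F_p^*Q-Q$ is positive definite almost everywhere. For a positive function $I(Y)$ we consider
\begin{align*}
Q^1_I&=\cos t\,\Big(I\,dt^2-\frac{I'^2}{I}\,dY^2\Big)+2I'\sin t\,dt\,dY,\\
Q^2_I&=2\sin t\,dt\,dY-\frac{I'}{I}\cos t\,dY^2.
\end{align*}

\begin{fact}\label{fact:Q}
The derivatives of these forms along the flow of the Hamiltonian $I(Y)\sin t$ are
\[\dot Q^1_I=II'\,dt^2+\Big(\frac{I'^3}{I}+2I'I''\Big)dY^2,\qquad
\dot Q^2_I=2I\sin^2t\,dt^2+\Big(\frac{I'^2}{I}+I''(1+\sin^2t)\Big)dY^2.\]
\end{fact}

\begin{proof}
Substitute $\dot t=I'\sin t$, $\dot Y=-I\cos t$ and the variational equations
\begin{equation}\label{eq:var}
(dt)^{\cdot}=I'\cos t\,dt+I''\sin t\,dY,\qquad (dY)^{\cdot}=I\sin t\,dt-I'\cos t\,dY.
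\end{equation}
In both cases the mixed terms cancel.
\end{proof}

\subsection{The limit model}\label{sec:model}

The matrix $M=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ acts on the torus $\R^2/\ell\Z^2$, and on the sphere obtained by dividing by $\pm\id$. It fixes the four cone points of this sphere. In orthonormal eigencoordinates it reads $(u,v)\mapsto(e^{-\lambda/2}u,e^{\lambda/2}v)$, with $\lambda>3$. The form $Q^\flat=dv^2-du^2$ descends to the sphere, and $M^*Q^\flat-Q^\flat$ is positive definite.

Around each cone point, write $u+iv=2\sqrt I\,e^{it/2}$ with $t\in\T$. Then $M$ is the time-one map of $\dot t=\lambda\sin t$, $\dot I=-\lambda I\cos t$. We introduce a new coordinate $Y$ by a relation $I=I(Y)$, where the profile $I(Y)$ is increasing and convex, with $I'=\lambda$ for $Y\ge2$. There are two cases.
\begin{itemize}
\item At two of the cone points, $z_1$ and $z_2$, we take $Y\ge0$ and $I=Y^{3/2}$ for $Y\le1$. We use $z=\sqrt{2Y}e^{it}$ as a smooth chart.
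\item At the two other ones we take $Y\in\R$ and $I=1+e^Y$ for $Y\le0$. The disks $\{I\le1\}$ are removed.
\end{itemize}
Near each cone point we replace the area form by $dt\wedge dY$, and $M$ by the time-one map of the Hamiltonian $I(Y)\sin t$. Where $I'=\lambda$, these are the flat area divided by $\lambda$ and the map $M$. So, for $\ell$ large, we obtain a symplectomorphism $g$ of an open cylinder. Near $z_i$ the Hamiltonian is $2^{-3/2}|z|^2\Im z$. Hence $g$ is smooth, $g(z_i)=z_i$ and $Dg(z_i)=\mathrm{Id}$.

In the coordinates $(t,Y)$ we have $Q^\flat=Q^1_I$. By Fact~\ref{fact:Q} and convexity, $g^*Q^\flat-Q^\flat$ is positive definite outside $\{z_1,z_2\}$. In the chart $z$, the coefficients of $Q^\flat$ are homogeneous of degree one and smooth away from $0$, hence Lipschitz. Since $|dz|^2=2Y\,dt^2+dY^2/(2Y)$, Fact~\ref{fact:Q} also gives
\begin{equation}\label{eq:cusp}
g^*Q^\flat-Q^\flat\ge \mathrm{const}\cdot|z|^2|dz|^2\qquad\text{near }z_i.
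\end{equation}

By Moser's theorem \cite{Mos65} we can identify the open cylinder symplectically with $\M$ in such a way that the local coordinates of the two ends become $(t,Y+Y_0)$ on $\{Y\le-Y_0\}$ and $(\pi-t,Y_0-Y)$ on $\{Y\ge Y_0\}$, for some $Y_0>0$. From now on $(t,Y)$ are the coordinates of $\M$. On both ends, $g$ is the time-one map of
\[(1+ax)\sin t,\qquad\text{where } x:=e^{-|Y|}\text{ and } a:=e^{Y_0}.\]

Let $\chi(Y)$ be a smooth function equal to $0$ for $|Y|\le Y_0$ and to $1$ for $|Y|\ge Y_0+1$. For $\zeta>0$, we define on the lower end of $Z_\kappa$
\[I_\kappa=1+ax+\chi\cdot(\kappa Y-ae^{-\Lambda}),\qquad Q_\kappa=Q^1_{I_\kappa}+\zeta\chi\, Q^2_{I_\kappa}.\]
We transport $Q_\kappa$ to the upper end by $\iota$, and we put $Q_\kappa=Q^\flat$ for $|Y|\le Y_0$. As $\kappa\to0$, the form $Q_\kappa$ converges on compact sets to the form $Q_0$ associated with $I_0=1+ax$. For $\zeta$ small,
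\begin{equation}\label{eq:Q0}
g^*Q_0-Q_0\ \text{ is positive definite on }\M\setminus\{z_1,z_2\}.
\end{equation}
This follows from Fact~\ref{fact:Q} for $|Y|\ge Y_0+4$. Elsewhere, the term containing $\zeta$ only contributes on a compact set which avoids $z_1$ and $z_2$.

\subsection{Lemma for the ends}

\begin{lemma}\label{lem:ends}
For every small enough $\zeta$ there are $\beta,Y_1>0$ with the following property. Let $(G_p)$ be a twist scheme with $d(G_p,g)\le\beta$ for all $p$. If $\kappa$ is small enough, every map $F=F_p$ of a realization at scale $\kappa$ satisfies $F^*Q_\kappa-Q_\kappa>0$ on $\{Y_1\le|Y|<\Lambda\}$.
\end{lemma}

\begin{proof}
The hypotheses are symmetric under $\iota$, so we only treat the lower end. There we write $Q=Q_\kappa$ and
\[I=I_\kappa=\kappa(Y+\Lambda)+a(x-e^{-\Lambda}),\qquad I'=\kappa+ax,\qquad I''=ax.\]
We take $Y_1\ge Y_0+10$ large and $\kappa$ small, so that $I'\le\zeta\le1$. Constants in $O(\cdot)$ and $\lesssim$ depend only on $g$. Put
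\[m_1=II',\qquad m_2=\kappa^2/I+x.\]
We have $\kappa(Y+\Lambda)\le I\le2$, and $I\ge1/2$ when $x\ge\kappa^2$. Therefore
\begin{equation}\label{eq:weights}
\kappa^2+x\le2Im_2,\qquad I'^2/I\lesssim m_2,\qquad I'(\kappa^2+x)\le 2m_1m_2.
\end{equation}

\emph{The reference map.} Let $\psi$ be the time-one map of $I\sin t$. It preserves $\{Y=-\Lambda\}$. Along an orbit of length one, $I$, $I'$ and $x$ change by bounded factors. By \eqref{eq:var},
\begin{equation}\label{eq:Dpsi}
D\psi=\begin{pmatrix}O(1)&O(x)\\O(I)&O(1)\end{pmatrix},
\end{equation}
and the same holds for the time-$s$ maps, $|s|\le1$. Since $m_2I^2\lesssim m_1$ and $m_1x^2\lesssim\zeta m_2$, these maps distort the form $m_1dt^2+\zeta m_2dY^2$ by a bounded factor. Integrating Fact~\ref{fact:Q} gives
\begin{equation}\label{eq:gain}
\psi^*Q-Q\ge c_1\,(m_1\,dt^2+\zeta m_2\,dY^2),
\end{equation}
where $c_1>0$ depends only on $g$.

\emph{Comparison of $F$ with $\psi$.} Write $F-\psi=(\Delta^t,\Delta^Y)$ and $p_k=\kappa^k+\beta x$. We claim that, for $\kappa$ small,
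\begin{equation}\label{eq:Delta}
|\Delta^t|+|\partial_t\Delta^t|+|\partial_Y\Delta^Y|\lesssim p_2,\qquad
|\partial_Y\Delta^t|\lesssim p_3,\qquad
|\Delta^Y|+|\partial_t\Delta^Y|\lesssim p_1I.
\end{equation}
Let $\psi_0$ be the time-one map of $\kappa(Y+\Lambda)\sin t$, and decompose
\[F-\psi=(A_\kappa-\psi_0)+R,\qquad R=(F-A_\kappa)-(\psi-\psi_0).\]
Both $A_\kappa$ and $\psi_0$ have the form $(t,Y)\mapsto(\varphi(t),(Y+\Lambda)/\varphi'(t)-\Lambda)$, and the two circle maps $\varphi$ differ by $O(\kappa^2)$ in $C^3$. As $Y+\Lambda\le I/\kappa$, the difference $A_\kappa-\psi_0$ satisfies \eqref{eq:Delta}.

Suppose $|Y|\le\sqrt\Lambda$. Then $I\ge1/2$, and up to order one we have
\begin{align*}
F-A_\kappa&=\li_\kappa G_p-\li_\kappa\ki+O(\kappa^{10})=(G_p-\ki)+O(\kappa|Y|x+\kappa^{10}),\\
\psi-\psi_0&=(g-\ki)+O(\kappa|Y|x+e^{-\Lambda}).
\end{align*}
The second line holds because the mixed derivative in $(k,a)$ of the time-one map of $(1+kY+ax)\sin t$ is $O(|Y|x)$ in $C^1$. Since $\kappa|Y|\le\sqrt\kappa$, we get $R=O(\beta x+\kappa^{10})$ in $C^1$, which implies \eqref{eq:Delta}.

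Suppose $|Y|\ge\sqrt\Lambda$. Then $x\le\kappa^{10}$, so $R=O(\kappa^{10})$ in $C^2$. The second component of $R$ vanishes on $\{Y=-\Lambda\}$, because the four maps preserve this circle. So this component and its $t$-derivative are $O(\kappa^{10}(Y+\Lambda))=O(\kappa^9I)$. This proves the claim.

\emph{Comparison of the forms.} The coefficients of $dt^2$, $2\,dt\,dY$ and $dY^2$ in $Q$ are
\[I\cos t,\qquad (I'+\zeta)\sin t,\qquad -(I'+\zeta)(I'/I)\cos t.\]
They and their $t$-derivatives are respectively $O(I)$, $O(\zeta)$ and $O(I'/I)$. Their $Y$-derivatives are $O(I')$, $O(x)$ and $O(x/I+I'^2/I^2)$. We apply the mean value theorem between the $1$-jets of $\psi$ and $F$, using \eqref{eq:Dpsi} and \eqref{eq:Delta}. Together with \eqref{eq:weights}, this bounds the coefficients of $F^*Q-\psi^*Q$ as follows:
\[
\begin{array}{rll}
dt^2:& I(p_2+\zeta p_1)&\lesssim(\zeta+\beta)\,m_1,\\[2pt]
dt\,dY:& p_2+p_3+p_1I'\ \lesssim\ \kappa I'+\beta x&\lesssim(\sqrt{I'}+\beta)\sqrt{m_1m_2},\\[2pt]
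dY^2:& p_3+p_2I'/I+p_1(x+I'^2/I)&\lesssim(I'+\beta)\,m_2.
\end{array}
\]
Fix $\zeta$ small compared with $c_1$. Then take $Y_1$ large and $\beta,\kappa$ small, so that $I'$ and $\beta$ are small compared with $\zeta$. The form $F^*Q-\psi^*Q$ is then bounded in absolute value by half the right-hand side of \eqref{eq:gain}.
\end{proof}

\subsection{Twist scheme}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Fix $\zeta$ such that \eqref{eq:Q0} and Lemma~\ref{lem:ends} hold, and let $\beta,Y_1$ be given by that lemma. For a symplectic map $F$ close to $g$, let $\mathcal J(F)\in\R^{10}$ consist of the vectors $F(z_i)-z_i$ and the traceless parts of the matrices $DF(z_i)$, for $i=1,2$. As $DF(z_i)$ is close to the identity and has determinant one, $\mathcal J(F)=0$ means that $F$ and $g$ have the same $1$-jets at $z_1$ and $z_2$.

Assume that $\mathcal J(F)=0$ and that $F$ is $2\beta$-close to $g$ in $C^2$ on $\{|Y|\le Y_1\}$. Near $z_i$ we have $F-g=O(\beta|z|^2)$ and $DF-Dg=O(\beta|z|)$, so
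\[|F^*Q^\flat-g^*Q^\flat|\lesssim\beta|z|^2|dz|^2.\]
We use \eqref{eq:cusp} near the points $z_i$, and \eqref{eq:Q0} and compactness elsewhere. After reducing $\beta$, we obtain for all small $\kappa$ and all such $F$:
\begin{equation}\label{eq:middle}
F^*Q_\kappa-Q_\kappa>0\quad\text{on }\{|Y|\le Y_1\}\setminus\{z_1,z_2\}.
\end{equation}

We now approximate $g$ by kicks and twists. Let $k$ be a smooth function equal to $ax\sin t$ on the ends. The time-one map of $\sin t+k$ is $\ki\circ\varphi$, where $\varphi$ is the time-one map of the time-dependent Hamiltonian $k(t,Y-s\cos t)$. The symplectomorphism $(\ki\circ\varphi)^{-1}\circ g$ has compact support. By the theorems of Smale and Moser \cite{Sma59,Mos65}, it equals $\tw_{2n\sigma}\circ\varphi'$, where $n\in\Z$ and $\varphi'$ is the end of a compactly supported symplectic isotopy. This isotopy is generated by Hamiltonians which are constant on each end. So $g=\ki\,\varphi\,\tw_{2n\sigma}\,\varphi'$, and Lemma~\ref{lem:shears} applies to $\varphi$ and $\varphi'$.

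Cut off the monomials of degrees one and two centered at $z_1$ and $z_2$. They span a ten-dimensional space of compactly supported Hamiltonians. For a suitable basis $(k_i)$ of this space, the time-one map $\varphi_p$ of $\sum p_ik_i$ satisfies $\mathcal J(\varphi_p\circ g)=p+O(|p|^2)$. Take a ball $\B=\{|p|\le r\}$ on which
\[d(\varphi_p\circ g,g)\le\beta/2,\qquad|\mathcal J(\varphi_p\circ g)-p|\le r/3.\]
Lemma~\ref{lem:shears}, applied to $\varphi_p$, $\varphi$ and $\varphi'$, gives a twist scheme $(G_p)_{p\in\B}$ with
\[d(G_p,g)\le\beta,\qquad|\mathcal J(G_p)-p|\le2r/3.\]

Let $(F_p)$ be a realization at a small scale $\kappa$. On $\{|Y|\le Y_1\}$, which contains $z_1$ and $z_2$, we have $F_p-G_p=O(\kappa)$ in $C^2$. So $p\mapsto p-\mathcal J(F_p)$ maps $\B$ continuously to itself. By Brouwer's theorem, $\mathcal J(F_p)=0$ for some $p$. By \eqref{eq:middle} and Lemma~\ref{lem:ends}, the form $F_p^*Q_\kappa-Q_\kappa$ is positive definite in the interior of $Z_\kappa$, except at two points. Lemma~\ref{lem:forms} concludes.
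\end{proof}

\section{Analytic realization}\label{sec:real}

We prove Theorem~\ref{thm:principle}. Fix $\r ho,\epsilon>0$ and an integer $N\ge3$. Let $\theta_j=2\pi j/N$, with indices modulo $N$, and let $\nu=1/(2N)$. For $0<s\le5$ we define the \emph{pieces} and the \emph{walls}
\begin{align*}
B_j(s)&=\{\theta_{j-1}-s\nu<\Re\theta<\theta_j+s\nu,\ |\Im\theta|<\rho+s,\ |y|<\rho+1+s\},\\
\Omega_j(s)&=B_j(s)\cap B_{j+1}(s).
\end{align*}

Let $c_0>0$ be small. By Runge's theorem in the variable $e^{iN\theta}$, there is a real $2\pi/N$-periodic trigonometric polynomial $b(\theta)$ with $|b|<c_0$ on the walls $\Omega_j(5)$ and $b(\pi/N)>1$. After multiplying $b$ by a number close to $1$, we may assume that $1$ is a regular value of $b$ on $\R$. For a real polynomial $h$ we put
\[P(\theta,y)=1-b(\theta)(1-y^2),\qquad H_h(\theta,y)=y\,\big(P(\theta,y)^2+(1-y^2)h(y)\big).\]
Then $H_h=\pm1$ on $\{y=\pm1\}$. The circle $\{y=0\}$ is invariant. For $h=0$ it crosses the curve of fixed points $\{P=0\}$, at least twice in each piece.

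We only consider polynomials with $|h|\le c_0$ on $\{|y|\le\rho+6\}$, so that $H_h$ is close to $y$ on the walls. There we solve $H_h(\theta,y)=E$ as $y=y(\theta,E)$, and we define the \emph{flow box chart}
\[\Psi_{j,h}(\theta,y)=\Big(\int_{\theta_j}^{\theta}\partial_Ey(\theta',E)\,d\theta',\ E\Big),\qquad E=H_h(\theta,y).\]
If $c_0$ is small enough, this chart is defined on $\Omega_j(4)$ and is as close as we wish to $(\theta-\theta_j,y)$. It is real, holomorphic and symplectic, and it conjugates the flow of $H_h$ to the unit speed translation of the first coordinate. We fix $c_0$ and $b$ from now on.

We denote by $\tau_h(E)$ the time that the real orbit of energy $E$ takes to go from $\{\theta=\theta_{j-1}\}$ to $\{\theta=\theta_j\}$, when it does so. This \emph{transit time} does not depend on $j$.

\subsection{Lemma for the twists}

\begin{lemma}\label{lem:transit}
Let $q\ge1$, and let $(W_p)_{p\in\B}$ be a continuous family of real polynomials of degree at most $D$. For small $\delta>0$ there are integers $n_\delta$ and real polynomials $h=h_{p,\delta}$ of degree at most $D$, continuous in $p$ and tending uniformly to $0$ with $\delta$, with the following property. For every $R>0$, when $\delta$ is small, $\tau_h$ is defined on $[-R\delta,R\delta]$ and extends holomorphically to $\{|E|\le R\delta\}$, and
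\[2\pi n_\delta-q\,\tau_h(\delta Y)\longrightarrow W_p(Y)\qquad(\delta\to0)\]
uniformly for $p\in\B$ and complex $|Y|\le R$.
\end{lemma}

\begin{proof}
We take $h=\mu^2\Gamma$, where $\mu>0$ is small and $\Gamma=\sum_{n\le D}\Gamma_ny^n$ is a bounded polynomial with $\Gamma_0$ close to $1$. The coefficients $\Gamma_n$ may be complex in the estimates.

Let $\theta^*_i$ be the zeros of $1-b$ in $(\theta_{j-1},\theta_j)$. They are simple, so $(P,y)$ are holomorphic coordinates near $(\theta^*_i,0)$. Let $J_i(P,y)=\pm\partial\theta/\partial P$, with the sign chosen so that $J_i(0,0)>0$. Fix a small $P_0>0$.

Outside the boxes $\{|P|\le P_0\}$, the speed on $\{y=0\}$ is bounded from below. So the time spent outside these boxes is holomorphic and bounded for $(E,h)$ in a fixed neighbourhood of $(0,0)$.

Inside a box we put $P=\mu\xi$ and $E=\mu^2e$. The level set is given by
\[y\,\big(\xi^2+(1-y^2)\Gamma(y)\big)=e.\]
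By the contraction principle there is $e_0>0$ such that this equation has a small solution $y(\xi,e)$ for all $\xi\in\R$ and complex $|e|\le e_0$. It is holomorphic in $(e,\Gamma)$ and satisfies $|y|+|\partial_ey|\le C/(1+\xi^2)$. The time needed to cross the box is
\[\int_{-P_0}^{P_0}J_i\,\partial_Ey\,dP=\frac1\mu\int_{|\xi|\le P_0/\mu}J_i(\mu\xi,y)\,\partial_ey\,d\xi.\]
Let $J(y)=\sum_iJ_i(0,y)$. By dominated convergence,
\[\mu\,\tau_h(\mu^2e)=\sum_{n\ge0} c_n^\mu(\Gamma)e^n\ \xrightarrow[\mu\to0]{}\ \int_\R J(y)\,\partial_ey\,d\xi=\sum_{n\ge0} c_n(\Gamma)e^n,\]
uniformly in $(e,\Gamma)$.

Expanding $y$ in powers of $e$ shows that $c_n$ depends only on $\Gamma_0,\dots,\Gamma_n$, that it is affine in $\Gamma_n$ for $n\ge1$, and that
\[\frac{\partial c_n}{\partial\Gamma_n}=-(n+1)J(0)\int_\R\frac{d\xi}{(\xi^2+\Gamma_0)^{n+2}}\ne0\qquad(n\le D).\]
So there is a real $\Gamma^*$ with $\Gamma^*_0=1$ and $c_1(\Gamma^*)=\dots=c_D(\Gamma^*)=0$, and the map $(c_0,\dots,c_D)$ is a local diffeomorphism at $\Gamma^*$. By Cauchy's estimates, $c_n^\mu\to c_n$ in $C^1$ near $\Gamma^*$. Hence, for $\mu$ small, $(c_0^\mu,\dots,c_D^\mu)$ has a real continuous inverse on a fixed neighbourhood of $(c_0(\Gamma^*),0,\dots,0)$.

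Define $r$ and $\mu$ by $\mu=r^{D+1/2}$ and $\delta=\mu^2r$. Choose $n_\delta$ such that $2\pi n_\delta\mu/q\to c_0(\Gamma^*)$. Writing $W_p=\sum w_nY^n$, we solve
\[c_0^\mu(\Gamma)=\frac{\mu}{q}(2\pi n_\delta-w_0),\qquad c_n^\mu(\Gamma)=-\frac{\mu w_n}{q\,r^n}\quad(1\le n\le D).\]
This is possible because $\mu r^{-D}=r^{1/2}\to0$. Finally, $E=\delta Y$ corresponds to $e=rY$. By Cauchy's estimates on the remainder,
\[2\pi n_\delta-q\tau_h(\delta Y)=W_p(Y)+O(r^{D+1}/\mu)=W_p(Y)+O(r^{1/2}).\]
\end{proof}

\subsection{Deformation of the complex structure}

\begin{prop}\label{prop:glue}
There are $q,L,c>0$, depending only on $N,\rho,\epsilon$, with the following property. For $1\le j\le N$, let
\begin{itemize}
\item $h_j$ be a real polynomial with $|h_j|\le c$ on $\{|y|\le\rho+6\}$;
\item $T_j$ be a real holomorphic symplectic map on $\{(t,E)\in\C/2\pi\Z\times\C:|\Im t|<L,\ |E|<L\}$, which is $c$-close to the identity and preserves the lines $\{E=\pm1\}$.
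\end{itemize}
Put $\Theta_j(t,E)=(t-q\tau_{h_j}(E),E)$. Suppose that $T_N\Theta_N\cdots T_1\Theta_1$ is defined on $\T\times[-\delta\Lambda,\delta\Lambda]$, where $\delta\Lambda<1$, and preserves this annulus. Then, in the coordinates $(t,Y)=(t,E/\delta)$, this map is induced by some $f\in\Symp$ with $|f-\id|_\rho<\epsilon$.
\end{prop}

\begin{proof}
Let $\phi_j$ be the time-$2\pi/q$ map of $H_{h_j}$. It is $O(1/q)$-close to the identity on $B_j(4)$, uniformly in $h_j$. We fix $q$ large, then $L=q(\rho+6)$, and then $c$ small.

In a flow box chart, let $t$ be $q$ times the first coordinate. Then $\phi_j$ reads $(t,E)\mapsto(t+2\pi,E)$, and this translation commutes with the lift of $T_j$ which is close to the identity. Reading $T_j$ in these charts, we put
\[\gamma_j=\Psi_{j,h_{j+1}}^{-1}\circ T_j\circ\Psi_{j,h_j}\qquad\text{on }\Omega_j(3).\]
This real holomorphic symplectic map is $O(c)$-close to the identity. It preserves $\{y=\pm1\}$ and satisfies $\gamma_j\phi_j=\phi_{j+1}\gamma_j$.

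Gluing the pieces by the $\gamma_j$ deforms the complexified cylinder, and Lemma~\ref{lem:split} embeds the result back into $\C/2\pi\Z\times\C$. It gives real holomorphic symplectic maps $\alpha_j$ on $B_j(2)$, $O(c)$-close to the identity, with $\alpha_{j+1}\gamma_j=\alpha_j$ on $\Omega_j(3/2)$. Hence the formulas
\[\hat f=\alpha_j\circ\phi_j\circ\alpha_j^{-1}\qquad\text{on }\alpha_j(B_j(1))\]
agree on overlaps. They define a real holomorphic symplectic map on $\A_{\rho+1/2}$, which is $O(1/q)$-close to the identity.

The curves $\alpha_j(\{y=\pm1\})$ fit together into two $\hat f$-invariant graphs $y=u_\pm(\theta)$, holomorphic on $\{|\Im\theta|<\rho+1/2\}$ and $O(c)$-close to $\pm1$. After an affine change of $y$, the mean of $u_\pm$ is $\pm1$. Let $u$ be the periodic function with zero mean such that $1+u'=(u_+-u_-)/2$. The symplectic map
\[(\theta,y)\mapsto\Big(\theta+u(\theta),\ \frac{y-(u_+(\theta)+u_-(\theta))/2}{1+u'(\theta)}\Big)\]
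sends the two graphs onto $\{y=\pm1\}$. Conjugating $\hat f$ by these two changes of coordinates, which are $O(c)$-close to the identity, gives $f\in\Symp$ with $|f-\id|_\rho<\epsilon$.

Consider a real point of the first piece with coordinates $(t,E)\in[0,2\pi]\times[-\delta\Lambda,\delta\Lambda]$ in the chart of its left wall. After a bounded number of iterates of $\phi_1$ it reaches the right wall, where its coordinates are $\Theta_1(t,E)$ modulo $2\pi$ in $t$. Passing to the second piece applies $T_1$, and so on. After $N$ walls the orbit is back in the initial rectangle, with coordinates $T_N\Theta_N\cdots T_1\Theta_1(t,E)$. The number of iterates is bounded, and it is locally constant away from the preimage of $\{t=0\}$. So this composition is induced by $f$.
\end{proof}

\subsection{Proof of the Principle}

We will define the maps $T_j$ by generating functions. Let $s(t,E')$ be real, holomorphic, $2\pi$-periodic in $t$, and small on $\{|\Im t|<L+1,\ |E'|<L+1\}$. The equations
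\[E=E'+\partial_ts(t,E'),\qquad t'=t+\partial_{E'}s(t,E')\]
define an exact symplectic map $(t,E)\mapsto(t',E')$ close to the identity on $\{|\Im t|<L,\ |E|<L\}$. It sends the graph $E=E_0+\partial_ts(t,E_0)$ into the line $\{E'=E_0\}$. In particular, it preserves $\{E=\pm1\}$ when $1-E'^2$ divides $s$. In the coordinates $(t,Y)=(t,E/\delta)$, it is generated by $\delta^{-1}s(t,\delta Y')$.

\begin{proof}[Proof of Theorem~\ref{thm:principle}]
Inserting trivial factors if needed, write
\[G_{p,\kappa}=T^0_N\,\tw_{W_N}\cdots T^0_1\,\tw_{W_1},\qquad N\ge3,\]
where each $T^0_j$ is a kick or $\li_\kappa$, and $T_N^0=\id$. The integer $N$, the kicks and the functions $W_j$ do not depend on $\kappa$. We fix $q,L,c$ by Proposition~\ref{prop:glue}. \emph{Only now} do we choose $\kappa$ small. All estimates below are uniform in $p$.

\emph{The complexified boundary circles.} Let $\mathcal D_\pm=\{Y\in\C:|Y\mp\Lambda|\le\Lambda/2\}$. Each $W_j$ extends holomorphically to a neighbourhood of $\mathcal D_\pm$, where it is constant up to $O(e^{-\Lambda/2})$. Start from a point $(t,\pm\Lambda)$ with $|\Im t|\le L+2$ and apply the factors one after the other. Each of them changes $Y$ by an amount bounded independently of $\kappa$, and changes $\Im t$ by $O(\kappa)$. So $Y$ stays well inside $\mathcal D_\pm$, and by \eqref{eq:A} the final point is
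\begin{equation}\label{eq:circle}
(t\mp\kappa\sin t,\ \pm\Lambda)+O(\kappa^{20}).
\end{equation}

\emph{Approximation of the twists.} The compact set $X=[-2\Lambda,2\Lambda]\cup\mathcal D_+\cup\mathcal D_-$ is connected and has connected complement. Apply Mergelyan's theorem to $W_j''$, integrate twice and symmetrize. This approximates $W_j$ by real polynomials, together with two derivatives, uniformly on $X$. Since $W_j$ is affine in $p$, the polynomials can be taken affine in $p$. Lemma~\ref{lem:transit} then gives polynomials $h_j$, as small as we wish, such that the $\Theta_j$, read in the coordinates $(t,Y)$, are arbitrarily close to the $\tw_{W_j}$ on $X$ with two derivatives. This holds for all sufficiently small $\delta$.

\emph{Approximation of the other factors.} For $j<N$ we generate $T_j$ by
\[s=-\delta(1-E'^2)U(t)\quad\text{if }T^0_j=\ki_{U'},\qquad\quad
s=\kappa E'(1-E'^2)\sin t\quad\text{if }T^0_j=\li_\kappa.\]
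The primitive $U$ is periodic because the kick functions have zero mean. For $\kappa$ and $\delta$ small, $T_j$ satisfies the hypotheses of Proposition~\ref{prop:glue}. In the coordinates $(t,Y)$, it converges to $T^0_j$ as $\delta\to0$, uniformly near the real and complex orbits considered here.

We can therefore arrange that $\tilde F_p=\Theta_NT_{N-1}\Theta_{N-1}\cdots T_1\Theta_1$, read in the coordinates $(t,Y)$, is $\kappa^{20}$-close to $G_{p,\kappa}$ in $C^2(Z_\kappa)$, and that it still satisfies \eqref{eq:circle}.

\emph{The last gluing map.} By \eqref{eq:circle}, the image of $\{Y=\pm\Lambda\}$ by $\tilde F_p$ contains a holomorphic graph
\[Y=\pm\Lambda+v_\pm(t),\qquad |\Im t|<L+1,\qquad v_\pm=O(\kappa^{20}).\]
All the factors are exact, so $v_\pm$ has zero mean. Let $U_\pm$ be its primitive with zero mean. We generate $T_N$ by
\[s(t,E')=\delta\sum_\pm U_\pm(t)\,\frac12\Big(1\pm\frac{E'}{\delta\Lambda}\Big)\frac{1-E'^2}{1-\delta^2\Lambda^2}.\]
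As $s$ is affine in $E'/\delta$ apart from the last factor, it is $O(\kappa^{20})$ on the whole domain $\{|\Im t|<L+1,\ |E'|<L+1\}$, however small $\delta$ is. So $T_N$ satisfies the hypotheses of Proposition~\ref{prop:glue}. In the coordinates $(t,Y)$, it is $O(\kappa^{20})$-close to the identity in $C^2$ on $\{|Y|\le2\Lambda\}$. Since $s(t,\pm\delta\Lambda)=\delta U_\pm(t)$, it sends the two graphs \emph{exactly} into $\{Y=\pm\Lambda\}$.

Hence $F_p=T_N\tilde F_p$ preserves both boundary circles of $Z_\kappa$, and therefore $Z_\kappa$ itself. The $C^2$ norm of $G_{p,\kappa}$ on $Z_\kappa$, measured from its first derivatives on, is bounded independently of $\kappa$. So $F_p$ is $\kappa^{10}$-close to $G_{p,\kappa}$ in $C^2(Z_\kappa)$. It depends continuously on $p$. Thus $(F_p)$ is a realization at scale $\kappa$, and Proposition~\ref{prop:glue} provides the maps $f_p$.
\end{proof}

\appendix
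\section{Results on symplectic maps}

The first lemma is a version of the criterion of Lewowicz and Markarian \cite{Lew80,Mar88}.

\begin{lemma}\label{lem:forms}
Let $F$ be a $C^1$ area preserving diffeomorphism of a compact surface. Let $Q$ be a measurable field of quadratic forms such that $F^*Q-Q$ is positive definite almost everywhere. Then the Lyapunov exponents of $F$ are non-zero almost everywhere.
\end{lemma}

\begin{proof}
For $k\ge2$, let $X_k$ be the set where $|Q(v)|\le k|v|^2$ and $(F^*Q-Q)(v)\ge|v|^2/k$ for all tangent vectors $v$. These sets cover almost all the surface, and almost every point of $X_k$ returns to $X_k$ with positive frequency. Take a vector $v\neq0$ at such a point, and put $v_n=DF^nv$ and $S_n=Q(v_n)$. The sequence $S_n$ increases, and at the return times
\[S_{n+1}-S_n\ge|v_n|^2/k\ge|S_n|/k^2.\]
If some $S_n$ is positive, then $S_n$ grows exponentially, and so does $|v_n|$ along the return times. Otherwise $|S_n|$ decays exponentially, and so does $|v_n|^2\le k|S_n|$ along the return times. In both cases the exponent of $v$ is non-zero.
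\end{proof}

Approximation of Hamiltonian maps by shears is well known (see for instance \cite{Ber22}). We need it with weights at infinity.

\begin{lemma}\label{lem:shears}
Let $(H_s)_{s\in[0,1]}$ be a smooth family of functions on $\M$, of the form $c_\pm(s)+e^{-|Y|}k_\pm(s,t)$ on fixed neighbourhoods of the ends. Its time-one map is a limit, for the distance $d$, of compositions of maps $\ki_{-V}\tw_W\ki_V$. Here $V$ is a trigonometric polynomial with zero mean, and $W$ is smooth and proportional to $e^{-|Y|}$ near each end.

If $H_s$ depends linearly on $p\in\B$, the convergence is uniform in $p$, with the $V$ independent of $p$ and the $W$ linear in $p$.
\end{lemma}

\begin{proof}
We measure vector fields by the norms $\|X\|_r=\max_{|\alpha|\le r}\sup e^{|Y|}|D^\alpha X|$. A bounded displacement changes the weight by a bounded factor. Hence, as on a compact manifold, flows and compositions are locally Lipschitz for $d$ on sets which are bounded for $\|\cdot\|_4$. Likewise, the time-$1/n$ map of a finite sum of fields differs by $O(n^{-2})$ from the composition of their time-$1/n$ maps. By subdividing time and using Gronwall's inequality, it is therefore enough to approximate the field of an autonomous $H$, for $\|\cdot\|_4$, by fields whose Hamiltonians are finite sums of functions $w(Y+V(t))$, with $w'$ proportional to $e^{-|Y|}$ near each end. Indeed, the time-$s$ map of such a function is $\ki_{-V}\tw_{sw'}\ki_V$.

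Truncating the Fourier series in $t$, we may assume that $H$ is the sum of a function of $Y$, which has the required form, and of finitely many terms $u(Y)V(t)$. Here $V$ is $\cos nt$ or $\sin nt$ with $n\ge1$, and $u$ is proportional to $e^{-|Y|}$ near each end. If $w'=u$, then
\[\frac{w(Y+\eta V(t))-w(Y)}{\eta}\longrightarrow u(Y)V(t)\qquad(\eta\to0)\]
in all the weighted norms. All these operations are linear in $H$, which gives the last assertion.
\end{proof}

The last lemma is a real and symplectic version of a splitting lemma of Forstneri\v c \cite{For03}. It plays the role that the Newlander--Nirenberg theorem has in \cite{Ber24}. We use the notation of Section~\ref{sec:real}.

\begin{lemma}\label{lem:split}
Let $\gamma_j$ be real holomorphic symplectic maps on $\Omega_j(3)$, $e$-close to the identity. If $e$ is small enough, there are real holomorphic symplectic maps $\alpha_j$ on $B_j(2)$, $O(e)$-close to the identity, such that $\alpha_{j+1}\circ\gamma_j=\alpha_j$ on $\Omega_j(3/2)$.
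\end{lemma}

\begin{proof}
We describe one step of a Newton scheme. Suppose that $\gamma_j=\id+u_j$ is symplectic, with $|u_j|\le e$ on $\Omega_j(s)$ for some $s\in[2,3]$. Let $\lambda>0$ be small, with $e\ll\lambda^4$.

We have $\operatorname{div}u_j=-\det Du_j=O(e^2/\lambda^2)$ on $\Omega_j(s-\lambda)$. This domain is convex. So Poincar\'e's homotopy formula gives a real holomorphic function $k_j=O(e)$ with $X_{k_j}-u_j=O(e^2/\lambda^2)$.

Next we solve $K_j-K_{j+1}=k_j$ on the walls. Let $\chi_j(\Re\theta)$ increase from $0$ to $1$ on $\{|\Re\theta-\theta_j|<\nu\}$. On $B_j(s-\lambda)$, let $K^0_j$ be equal to $\chi_jk_j$ on the right wall, to $(\chi_{j-1}-1)k_{j-1}$ on the left wall, and to $0$ elsewhere. Then $K^0_j-K^0_{j+1}=k_j$. So the functions $\partial K_j^0/\partial\bar\theta$ patch into one function, which is $O(e)$ and holomorphic in $y$. The Cauchy transform in the variable $e^{i\theta}$ gives a $\bar\partial$-primitive of it, which is $O(e)$ and holomorphic in $y$. Subtracting this primitive from the $K^0_j$ and symmetrizing, we get real holomorphic solutions $K_j=O(e)$.

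Let $a_j$ be the time-one map of $K_j$. By Cauchy's estimates, $a_j=\id+O(e/\lambda)$ on $B_j(s-3\lambda)$, and on $\Omega_j(s-10\lambda)$
\[a_{j+1}\gamma_ja_j^{-1}=\id+u_j-X_{k_j}+O(e^2/\lambda^4)=\id+O(e^2/\lambda^4).\]
We iterate, with $\lambda=2^{-n}/100$ at step $n\ge0$. The errors decrease quadratically, and the parameter $s$ stays above $5/2$. The compositions of the successive maps $a_j$ converge on $B_j(2)$ to the required maps $\alpha_j$.
\end{proof}

\end{document}
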